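\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\tor}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Persistent resonances and the arithmetic transition]{On persistent resonances and the failure of the sharp arithmetic transition for analytic quasi-periodic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
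Let $H(x,\omega)$ be the Schr\"odinger operator on $\ell^2(\IZ)$ with potential $V(x+n\omega)$, where $V$ is real-analytic. Let $L(E)$ be its Lyapunov exponent and $\beta(\omega)$ the exponential rate at which $\omega$ is approximated by rationals. For the almost Mathieu operator, and more generally at energies of Type~I, the spectrum is pure point for almost every $x$ wherever $L(E)>\beta(\omega)$. Jitomirskaya and Liu conjectured that this holds for general analytic potentials. We show that it does not, even after the obvious exceptions $V(kx)$ are excluded. For every $\beta>0$ we construct a frequency with $\beta(\omega)=\beta$ and an even analytic potential of minimal period one whose spectrum is purely singular continuous, for all $x$, in an interval on which $L(E)$ is as close to $2\beta$ as we wish. The cause is a resonance between two different wells of $V$ which persists at all phases. It gives the equation a symmetry, in one band of energies, that the potential does not have.
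\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{sec:intro}

This paper concerns the spectral type of the equation
\begin{equation}\label{eq:sch}
[H(x,\omega)\psi](n)\equiv-\psi(n-1)-\psi(n+1)+V(x+n\omega)\psi(n)=E\psi(n)
\end{equation}
at Liouville frequencies. Here $V$ is a real-analytic function on $\tor=\IR/\IZ$ and $\omega$ is irrational. We write $\Sigma_\omega$ for the spectrum, which is independent of $x$, and $L(E)$ for the Lyapunov exponent. With $\|\cdot\|$ the distance to $\IZ$, set
\[
\beta(\omega)=\limsup_{n\to\infty}\frac{-\log\|n\omega\|}{n}.
\]
Gordon's argument \cite{Gor}, \cite{AvrSim}, in the sharp form of \cite{AviYouZho}, shows that there are no eigenvalues where $L(E)<\beta(\omega)$. The converse is the statement
\begin{equation}\label{eq:AAJ}
\text{for a.e.\ $x$, the spectrum of $H(x,\omega)$ is pure point in }\{E: L(E)>\beta(\omega)\}.
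\end{equation}
It is known as the sharp arithmetic, or Aubry--Andr\'e--Jitomirskaya, transition.

For $V=2\lambda\cos2\pi x$ it was conjectured in \cite{Jit1}. It was proved for Diophantine $\omega$ by Jitomirskaya \cite{Jit2}, and for all $\omega$ by Avila, You and Zhou \cite{AviYouZho} and by Jitomirskaya and Liu \cite{JitLiu}. The last paper also finds the exact asymptotics of the eigenfunctions, and its introduction conjectures that they hold for general analytic potentials and almost every phase. This conjecture contains \eqref{eq:AAJ}.

There is a good deal of evidence in its favor. Bourgain and Goldstein \cite{BouGol} proved localization in $\{L>0\}$ for every analytic $V$ and almost every $\omega$. For a fixed Diophantine frequency see Han and Schlag \cite{HanSch} (even potentials, acceleration one) and Cao, Shi and Zhang \cite{CaoShiZha} (large coupling). The strongest result at Liouville frequencies is due to Ge and Jitomirskaya \cite{GeJit}. They prove \eqref{eq:AAJ} for all $\omega$ at energies of Type~I, which for $L>0$ means that Avila's acceleration \cite{Avi} equals one. Higher accelerations do occur on sets of positive measure \cite{LiaWanXu}, and spectral gaps can collapse there, see \cite{LiWanWanZho} and the account in \cite{GeJitYou}.

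One exception to \eqref{eq:AAJ} is evident. The potential $2\lambda\cos4\pi x$ defines an almost Mathieu operator with frequency $2\omega$, and $\beta(2\omega)$ may equal $2\beta(\omega)$. But in that case the frequency has merely been misnamed. The question is whether \eqref{eq:AAJ} holds for all analytic $V$ of \emph{minimal} period one. The answer is no.

\begin{theorem}\label{th:main}
Let $0<\beta<\gamma<2\beta$ and $\varepsilon>0$. There exist an irrational $\omega$ with $\beta(\omega)=\beta$, an even real-analytic potential $V$ of minimal period one, and an open interval $I$ such that
\begin{enumerate}
\item $I\cap\Sigma_\omega\ne\emptyset$;
\item $\gamma-\varepsilon\le L(E)\le\gamma$ for all $E\in I$;
\item for every $x\in\tor$ the spectrum of $H(x,\omega)$ in $I$ is purely singular continuous.
\end{enumerate}
\end{theorem}

Taking $\varepsilon<\gamma-\beta$ disproves \eqref{eq:AAJ}, and with it the conjecture of \cite{JitLiu}, in the class of analytic potentials of minimal period one. The potential is finely tuned to the frequency, and the theorem makes no claim about typical potentials or about $\beta(\omega)=0$.

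We derive Theorem~\ref{th:main} from a structural result. It is convenient to write $\omega=1/(2\alpha)$, so that a half-period of $V$ takes $\alpha$ steps of the rotation. We assume that the continued fraction denominators $q_k$ of $\alpha$ satisfy
\begin{equation}\label{eq:arith}
q_k\text{ is odd and }q_{k+1}\ge e^{2\pi q_k}\quad\text{for all large }k.
\end{equation}

\begin{theorem}\label{th:hidden}
Given $\gamma>0$ there are $\rho_0,C>0$ with the following property. Let $\alpha$ be sufficiently large and satisfy \eqref{eq:arith}, and put $\omega=1/(2\alpha)$, $\mu=\alpha^{-4}$. Then there exist an even real-analytic $V$ of minimal period one and functions $W(\theta)$, $\tau(\theta,\lambda)$ as follows.
\begin{enumerate}
\item $W$ and $\tau$ are $1$-periodic in $\theta$, holomorphic for $|\operatorname{Im}\theta|<\rho_0/2$, $|\lambda|<3$, real for real arguments, and
\[
|W(\theta)-\cos2\pi\theta|\le C\alpha^{-2},\qquad C^{-1}\le\mu e^{\gamma\alpha}|\tau(\theta,\lambda)|\le C.
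\]
\item For real $\theta$ and $\lambda\in(-3,3)$ there is a linear bijection $\psi\mapsto f$ from the solutions of $H(\omega\theta,\omega)\psi=\mu\lambda\psi$ onto the solutions of
\begin{equation}\label{eq:reduced}
\tau(\theta_j,\lambda)f_{j+1}+\tau(\theta_{j-1},\lambda)f_{j-1}=\bigl(W(\theta_j)-\lambda\bigr)f_j,\qquad \theta_j=\theta-j\alpha.
\end{equation}
With $n_j=[j\alpha-\theta]$, the quantities $|f_j|+|f_{j+1}|$ and $|\psi(n_j)|+|\psi(n_j+1)|$ are comparable, uniformly in $j$ and $\psi$.
\item $\operatorname{dist}(0,\Sigma_\omega)\le C\mu\alpha^{-2}$.
\end{enumerate}
\end{theorem}

The shift $x\mapsto x+\frac12$ changes $V$, but in \eqref{eq:reduced} it only changes $j$ by one. Thus for $|E|<3\mu$ the equation behaves as if $V$ had period $\frac12$, and Gordon's argument applies over half the usual distance.

Our construction is related to the description of resonances by Goldstein and Schlag \cite{GolSch}, which extends that of Sinai \cite{Sin}. There the finite-volume eigenvalues are studied as analytic functions of the phase, by means of Weierstrass preparation. Where one graph meets a translate of another, the operator is governed by a small matrix with the graphs on the diagonal and the tunneling amplitude off the diagonal. In \cite{GolSch} crossings of opposite slope are used to open gaps, and unwanted coincidences are removed by discarding frequencies. Our aim is the opposite: we make the graphs and the tunneling amplitudes of two different wells coincide identically. There are three steps.

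\begin{enumerate}
\item[(a)] In Section~\ref{sec:wells} we take for $V$ a chain of nearly identical wells, two in each period. Near the ground state energy of one well, \eqref{eq:sch} is exactly equivalent to a Jacobi matrix with one site per well and an energy-dependent hopping. Reductions of this kind go back to \cite{HelSjo} and \cite{BusFed}.
\item[(b)] We make the even and odd wells slightly different and try to undo the effect of this on the Jacobi matrix. The diagonal can be restored by adjusting the depths of the wells. The hopping is a function of the energy, so it cannot be restored by adjusting the barriers alone. In Section~\ref{sec:match} we combine such an adjustment with an energy-dependent change of unknowns modeled on the Toda flow \cite{Tod}. This leads to a nonlinear equation with the small divisors $\cos\pi n\alpha$.
\item[(c)] In Section~\ref{sec:solve} we solve that equation by induction on the scales $q_k$. The frequency is not of Brjuno type, so the usual KAM estimates are unavailable. Two facts replace them: the $q_k$ are odd, and the linearized equation is reversible. The use of reversibility to remove averages is due to Moser \cite{Mos}. The use of the product over one approximate period is related to the method of Avila, Fayad and Krikorian \cite{AviFayKri}.
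\end{enumerate}
Both theorems are proved in Section~\ref{sec:proofs}.

\section{A review of the basic tools}\label{sec:tools}

Constants $C,c$, and those in $O(\cdot)$, depend only on $\gamma$. We write $e(\theta)=e^{2\pi i\theta}$. Let $\cD=\{\lambda\in\IC:|\lambda|<3\}$, and let $\cX$ be the space of bounded holomorphic functions on $\cD$ with the supremum norm. For a Banach space $Y$, let $Y_\rho$ be the space of bounded holomorphic $1$-periodic $Y$-valued functions on $|\operatorname{Im}\theta|<\rho$, with supremum norm $\|\cdot\|_\rho$. A function or map is called \emph{real} if it commutes with complex conjugation of all variables.

\medskip\noindent\emph{(a) Weierstrass preparation in the energy}

\begin{lemma}\label{lem:weier}
Let $|W^0|\le\frac52$ and $p\in\cX$, and suppose that $\delta=\|p-(W^0-\lambda)\|$ is small. Then $p=(W-\lambda)\hat p$ with $W=W^0+O(\delta)$ and $\hat p=1+O(\delta)$ in $\cX$. Both $W$ and $\hat p$ depend holomorphically on $p$.
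\end{lemma}

\begin{proof}
By Rouch\'e's theorem $p$ has exactly one zero $W$ in $\cD$, and $|W-W^0|\le\delta$. It is holomorphic in $p$ by the residue theorem. Apply the maximum principle to $\hat p-1=(p-(W-\lambda))/(W-\lambda)$.
\end{proof}

\noindent\emph{(b) Three-term recurrences}

\medskip
Consider a two-dimensional vector space with a nonzero alternating form $\{\cdot,\cdot\}$ and linear functionals $\ell_j$, $j\in\IZ$. The number
\[
\Omega(i,j)=\frac{\ell_i(F)\ell_j(G)-\ell_j(F)\ell_i(G)}{\{F,G\}}
\]
is independent of the basis $F,G$. Suppose that $\Omega(j,j+1)\neq0$. Any three functionals are linearly dependent, and Cramer's rule shows that $u_j=\ell_j(\psi)$ satisfies
\begin{equation}\label{eq:three}
t_ju_{j+1}+t_{j-1}u_{j-1}=p_ju_j,\qquad t_j=\frac1{\Omega(j,j+1)},\quad p_j=t_{j-1}t_j\,\Omega(j-1,j+1).
\end{equation}
Every solution of \eqref{eq:three} arises from exactly one $\psi$. Let $\eta^\pm$ be the vectors with $\ell_j(\eta^\pm)=1$ and $\ell_{j\pm1}(\eta^\pm)=0$. Then $\ell_{j+1}(\eta^-)=p_j/t_j$, and computing $\Omega(j,j+1)$ on this pair gives
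\begin{equation}\label{eq:pwr}
p_j=-\{\eta^-,\eta^+\}.
\end{equation}
Finally, if $p_j=(W_j-\lambda)\hat p_j$ with $\hat p_j\ne0$, then $u_j'=\hat p_j^{1/2}u_j$ satisfies the \emph{normal form}
\begin{equation}\label{eq:normal}
\tau_ju'_{j+1}+\tau_{j-1}u'_{j-1}=(W_j-\lambda)u'_j,\qquad\tau_j=t_j\,\hat p_j^{-1/2}\hat p_{j+1}^{-1/2}.
\end{equation}

\noindent\emph{(c) Reversible difference operators}

\medskip
Fix an irrational $\alpha$. Put $T^nf(\theta)=f(\theta+n\alpha)$ for $n\in\frac12\IZ$, and
\[
Jf(\theta)=f(-\theta),\qquad D_\pm=T^{1/2}\pm T^{-1/2}.
\]
A \emph{difference operator} is a sum $\cK=\sum_n\cK_n(\theta)T^n$, taken either over $\IZ$ or over $\IZ+\frac12$, whose coefficients are periodic holomorphic functions with values in bounded linear maps, and for which
\[
|\cK|_\rho=\sum_n2^{|n|}\|\cK_n\|_\rho<\infty.
\]
This norm is submultiplicative and dominates the operator norm. Since $\alpha$ is irrational, the coefficients are determined by the operator.

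\begin{lemma}\label{lem:division}
Let $\cA$ be a difference operator on $\cX_\rho$ with exponents in $\IZ+\frac12$ which commutes with $J$. If $\varepsilon=|\cA-D_+|_\rho$ is less than a small absolute constant, then
\begin{equation}\label{eq:factor}
\cA=\cU\bigl(1+A(\theta)T^{-1}\bigr)T^{1/2},\qquad |\cU-1|_\rho+\|A-1\|_\rho\le C\varepsilon,
\end{equation}
where $A(0)=1$ and $A(-\theta)=A(\theta)^{-1}$. The factors are Lipschitz functions of $\cA$, they are compatible with restriction to smaller strips, and they are real if $\cA$ is.
\end{lemma}

\begin{proof}
We have $T^{n+1}+T^n=T^{n+1/2}D_+$ and $2T^{1/2}=D_-+D_+$. Hence for half-integer $n$,
\[
T^n=u_nD_+\pm\tfrac12D_-,
\]
where $u_n$ is a combination of the $T^j$, $j\in\IZ$, $|j|<|n|$, with coefficients at most one in size. So every $\cK$ with half-integer exponents can be written as $\cK=uD_++\kappa(\theta)D_-$ with $|u|_\rho+\|\kappa\|_\rho\le C|\cK|_\rho$. This decomposition is unique. Indeed, the alternating sum of the coefficients of $\cK$ determines $\kappa$, and $uD_+=0$ forces $u=0$ because the coefficients of $u$ tend to zero.

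The equation $\cA=(1+u)(D_++\kappa D_-)$ reads $uD_++\kappa D_-=\cA-D_+-u\kappa D_-$. By the contraction principle it has a unique small solution, which is $O(\varepsilon)$ and Lipschitz in $\cA$. Since $JD_\pm J=\pm D_\pm$, the pair $(JuJ,-\kappa(-\theta))$ is also a solution. Thus $\kappa$ is odd. Take $\cU=(1+u)(1+\kappa)$ and $A=(1+\kappa)^{-1}(1-\kappa)$. The remaining claims follow from uniqueness.
\end{proof}

\noindent\emph{(d) Gordon's lemma}

\medskip
We use the following version, which is in essence that of \cite{AviYouZho}.

\begin{lemma}\label{lem:gordon}
Let $B:\tor\to SL(2,\IR)$ be Lipschitz with $\|B\|\le e^a$, and let $\beta(\alpha)>a$. If $\Psi_{j+1}=B(\theta-j\alpha)\Psi_j$ for all $j\in\IZ$, and $\Psi_j\to0$ as $|j|\to\infty$, then $\Psi_0=0$.
\end{lemma}

\begin{proof}
Let $B_q(\theta)$ be the product which sends $\Psi_0$ to $\Psi_q$, and put $M=B_q(\theta)$. Along a suitable sequence $q\to\infty$, telescoping gives $\|B_q(\theta\pm q\alpha)-M\|=O(qe^{aq}\|q\alpha\|)\to0$. The same holds for the inverses, since the determinants equal one. Therefore $M\Psi_0$, $M^2\Psi_0$ and $M^{-1}\Psi_0$ differ by $o(1)$ from $\Psi_q$, $\Psi_{2q}$ and $\Psi_{-q}$, and all tend to zero. Suppose $\Psi_0\ne0$. Then $M+M^{-1}=(\operatorname{tr}M)I$ gives $\operatorname{tr}M\to0$. Hence $\Psi_0=(\operatorname{tr}M)M\Psi_0-M^2\Psi_0\to0$, a contradiction.
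\end{proof}

\section{Reduction of a chain of wells to a Jacobi matrix}\label{sec:wells}

We measure position by $s=x/\omega$, so that the orbit is $s=\theta+n$ and the wells sit at the points $j\alpha$. In this section the parameters of the wells are arbitrary sequences. They will be tied to the phase in Section~\ref{sec:match}.

The model well is chosen so that its ground state energy is zero for every $\theta$. Put
\[
\varphi(s)=\frac1{\cosh\gamma s},\qquad
\chi(s)=\varphi(s)\Bigl(\frac{\sinh2\gamma s}{4\sinh\gamma}+\frac s2\cosh\gamma\Bigr),
\]
\[
U(s)=2\cosh\gamma+v(s),\qquad v(s)=-\frac{2\cosh\gamma\,\sinh^2\gamma}{\cosh^2\gamma s+\sinh^2\gamma}.
\]
Both $\varphi$ and $\chi$ solve $f(s+1)+f(s-1)=U(s)f(s)$. For sequences we use the Wronskian $\{F,G\}(n)=F(n)G(n+1)-F(n+1)G(n)$. Along any orbit, $\{\varphi,\chi\}=1$.

Let $g(s)=e^{-s^2}$, and define the even $1$-periodic functions
\begin{gather*}
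N(\theta)=\sum_n\varphi^2(\theta+n),\qquad K(\theta)=\sum_n(g\varphi)(\theta+n),\\
G_1(\theta)=\sum_n(g\varphi^2)(\theta+n),\qquad G_2(\theta)=\sum_ng(\theta+n).
\end{gather*}
Fix $0<\rho_0<\min(\frac1{10},\frac1{2\gamma})$ so small that all four have positive real part for $|\operatorname{Im}\theta|\le\rho_0$. In this strip $|\cos2\pi\theta|\le2$. The three even profiles
\[
g_1=gN/G_1,\qquad g_2=-2\sinh\gamma\cdot g/G_2,\qquad g_3=s^2g
\]
will change the depth of a well, the height of a barrier, and the shape of a well. They are normalized so that
\begin{equation}\label{eq:profiles}
\sum_n(g_1\varphi^2)(\theta+n)=N(\theta),\qquad\sum_ng_2(\theta+n)=-2\sinh\gamma.
\end{equation}

Let $\alpha$ be large, and put $r=\alpha^{-2}$, $\mu=r^2$. Given complex sequences $Z=(w_j,z_j,y_j)_{j\in\IZ}$, set $s_j=s-j\alpha$ and
\begin{equation}\label{eq:pot}
\cV(s)=2\cosh\gamma+\sum_j\Bigl[v(s_j)+\mu(\cos2\pi s_j+w_j)g_1(s_j)+\mu y_jg_3(s_j)+z_jg_2\bigl(s_j-\tfrac\alpha2\bigr)\Bigr].
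\end{equation}
We assume that
\begin{equation}\label{eq:ball}
\sup_j4^{-|j|}\max\bigl(|w_j|/r,\ |z_j|/r,\ |y_j|/\mu\bigr)<1.
\end{equation}
Allowing this growth is a device: through Cauchy's estimates it will show that distant wells have little influence. For $|\operatorname{Im}\theta|<\rho_0$ and $\lambda\in\cD$, consider the equation
\begin{equation}\label{eq:chain}
\psi(n+1)+\psi(n-1)=\bigl(\cV(\theta+n)-\mu\lambda\bigr)\psi(n)
\end{equation}
and the functionals $\ell_j(\psi)=\sum_ng(\theta+n-j\alpha)\psi(n)$ on its solutions.

Replacing $\theta$ by $\theta+1$ only relabels the sites, so in estimates we may take $|\operatorname{Re}\theta|\le\frac12$. Then $|\cV(\theta+n)|\le C4^{|n|/\alpha}$, whence
\begin{equation}\label{eq:growth}
|\psi(n)|\le\exp\bigl(C|n|+n^2/\alpha\bigr)\bigl(|\psi(0)|+|\psi(1)|\bigr).
\end{equation}
Thus the series for $\ell_j$ converge uniformly, and $\Omega(i,j)$ is holomorphic in $(\theta,Z,\lambda)$ and $1$-periodic in $\theta$. Recall that $\theta_j=\theta-j\alpha$.

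\begin{prop}\label{prop:reduce}
Let $\alpha$ be large and $|j|\le4$. Then the normal form \eqref{eq:normal} of \eqref{eq:chain} is defined at the index $j$. Its coefficients $W_j\in\IC$ and $\tau_j\in\cX$ are real holomorphic functions of $(\theta,Z)$, they are $1$-periodic in $\theta$, and
\begin{equation}\label{eq:Wtau}
W_j=\cos2\pi\theta_j+w_j+O(\alpha\mu),\qquad\log\frac{\tau_j}{\tau^0(\theta_j)}=z_j+O(\alpha\mu),
\end{equation}
where $\tau^0(\theta)=8\sinh\gamma\cdot e^{-\gamma\alpha}\mu^{-1}N(\theta)^{-1/2}N(\theta-\alpha)^{-1/2}$.
\end{prop}

We first follow a solution from the middle of a barrier to the center of a well. Let $m=[\alpha/2]$, and write $\varphi,\chi$ for $\varphi(\theta+n),\chi(\theta+n)$. The deviation $P(n)=\cV(\theta+n)-\mu\lambda-U(\theta+n)$ from the model well satisfies
\begin{equation}\label{eq:P}
|P(n)|\le C\bigl(\mu+re^{-(|n|-m)^2/2}\bigr)\quad\text{for }|n|\le m+2.
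\end{equation}
In particular $\sum_{|n|\le m}|P(n)|\le Cr$. For a solution $\psi$ of \eqref{eq:chain} put $a(n)=\{\psi,\chi\}(n)$ and $b(n)=\{\varphi,\psi\}(n)$. Then $\psi=a(n)\varphi+b(n)\chi$ at the sites $n$ and $n+1$, and
\begin{equation}\label{eq:ab}
a(n-1)=a(n)+(P\chi\psi)(n),\qquad b(n-1)=b(n)-(P\varphi\psi)(n).
\end{equation}

\begin{lemma}\label{lem:half}
Suppose that $|\psi(m)|+|\psi(m+1)|=O(e^{-\gamma m})$. Then
\begin{enumerate}
\item $\psi(n)=a(m)\varphi+b(m)\chi+O(re^{-\gamma n})=O(e^{-\gamma n})$ for $0\le n\le m$;
\item $\psi(n)=a(0)\varphi+O(\alpha\mu e^{-\gamma n})$ for $0\le n\le m/2$;
\item $b(0)=O(\mu)$ and $\ell_0(\psi)=a(0)K(\theta)+O(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\varphi|\le Ce^{-\gamma|n|}$ and $|\chi|\le Ce^{\gamma|n|}$. The quantity $M(n)=|a(n)|+e^{2\gamma n}|b(n)|$ satisfies $M(m)\le C$ and, by \eqref{eq:ab}, $M(n-1)\le(1+C|P(n)|)M(n)$. So $M(n)\le C$ on $[0,m]$. Summing \eqref{eq:ab} now gives (1). With \eqref{eq:P} it also gives
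\[
|b(n)|\le C(\mu e^{-2\gamma n}+e^{-2\gamma m}),\qquad |a(n)-a(0)|\le C\alpha\mu\quad(0\le n\le m/2).
\]
This proves (2) and the bound on $b(0)$.

The difference $\psi-a(0)\varphi$ is $O(\mu)$ at $n=0,1$, and it solves \eqref{eq:chain} with the source term $a(0)P\varphi$. The source is $O(\mu)$ for $|n|\le m/2$, so the difference is at most $\mu C^{|n|+1}$ there. For larger $|n|$ use \eqref{eq:growth}. Summing against the Gaussian $g$ gives (3).
\end{proof}

The lemma applies in the same way on either side of each of the wells $|j|\le6$, and with $m$ changed by a bounded amount.

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
It is enough to carry out the estimates for $t_0$ and $p_0$.

\emph{The hopping.} Let $F$ and $G$ be the solutions of \eqref{eq:chain} which agree at $n=m,m+1$ with $\varphi(\theta+n)$ and $\varphi(\theta+n-\alpha)$, respectively. At these sites, with $s=\theta+n$,
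\[
\varphi(s)\approx2e^{-\gamma s},\qquad\varphi(s-\alpha)\approx2e^{\gamma(s-\alpha)},\qquad\chi(s)\approx\frac{e^{\gamma s}}{4\sinh\gamma},
\]
with relative errors $O(\alpha e^{-\gamma\alpha})$. Hence $\{F,G\}=8\sinh\gamma\cdot e^{-\gamma\alpha}(1+O(\mu))$. Also, $a(m)=O(\mu)$ for $G$, so that $a(0)=O(r)$ and $\ell_0(G)=O(r)$ by \eqref{eq:ab} and the lemma.

For $F$ we have $a(m)=1$ and $b(m)=0$. The product $\varphi\chi$ is bounded and tends to $1/(2\sinh\gamma)$ exponentially. By \eqref{eq:ab} and part (1) of the lemma,
\[
a(0)=1+\sum_{n=1}^mP\varphi\chi+O(r^2)=1+\frac{z_0}{2\sinh\gamma}\sum_{n\le m}g_2\bigl(\theta+n-\tfrac\alpha2\bigr)+O(\alpha\mu).
\]
Part (3) turns this into a formula for $\ell_0(F)$. At the well $j=1$ the roles of $F$ and $G$ are exchanged, and the sum runs over $n>m$. By \eqref{eq:profiles},
\[
\ell_0(F)\ell_1(G)=K(\theta_0)K(\theta_1)\bigl(1-z_0+O(\alpha\mu)\bigr),\qquad\ell_0(G)\ell_1(F)=O(r^2).
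\]
Thus $\Omega(0,1)\ne0$ and
\begin{equation}\label{eq:t0}
t_0=\frac{8\sinh\gamma\cdot e^{-\gamma\alpha}}{K(\theta_0)K(\theta_1)}\exp\bigl(z_0+O(\alpha\mu)\bigr).
\end{equation}

\emph{The diagonal.} Let $\eta^\pm$ be as in \eqref{eq:pwr} with $j=0$, and let $a^\pm,b^\pm$ be their coefficients at $n=0$. By the estimates just proved, $\eta^+$ is a combination of $F$ and $G$ with bounded coefficients, so the lemma applies to it. Part (3) gives $a^+=1/K(\theta)+O(\mu)$. Summing \eqref{eq:ab}, and using (2) for $n\le m/2$ and (1) beyond, we get
\[
b^+=-\frac1{K(\theta)}\sum_{1\le n\le m/2}P\varphi^2+O(\alpha\mu^2).
\]
In the same way $a^-=1/K(\theta)+O(\mu)$ and
\[
b^-=\frac1{K(\theta)}\sum_{-m/2\le n\le0}P\varphi^2+O(\alpha\mu^2).
\]
Since $\cos2\pi(\theta+n)=\cos2\pi\theta$, it follows from \eqref{eq:pwr} and \eqref{eq:profiles} that
\[
p_0=a^+b^--a^-b^+=\frac{\mu N(\theta)}{K(\theta)^2}\bigl(\cos2\pi\theta+w_0-\lambda+O(\alpha\mu)\bigr).
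\]
By Lemma~\ref{lem:weier}, $p_0=(W_0-\lambda)\hat p_0$ with $W_0$ as in \eqref{eq:Wtau} and $\hat p_0=\mu NK^{-2}(1+O(\alpha\mu))$. We take for $\hat p_0^{1/2}$ the root close to $(\mu N)^{1/2}/K$. Together with \eqref{eq:t0} and \eqref{eq:normal} this gives the formula for $\tau_0$.
\end{proof}

\section{The matching equation for even and odd wells}\label{sec:match}

We now change the unknowns in \eqref{eq:normal} so as to add a difference $\xi_j(\lambda)-\xi_{j+1}(\lambda)$ to $\log\tau_j$. The change by itself produces only those $\xi_j$ which vanish near $\lambda=W_j$. The missing value of $\xi_j$ is supplied by the barriers.

Given $\xi_j\in\cX$, put $c_j=\cos2\pi\theta_j$ and
\begin{equation}\label{eq:xi}
\zeta_j=\xi_j(c_j),\qquad z_j=\zeta_j-\zeta_{j+1},\qquad\sigma_j=\frac{\xi_j-\zeta_j}{c_j-\lambda}\in\cX.
\end{equation}
Our parameters are now $X=(w_j,\xi_j,y_j)_{j\in\IZ}$, with the norm
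\[
\|X\|_*=\sup_j4^{-|j|}\max\bigl(|w_j|/r,\ \|\xi_j\|/r,\ |y_j|/\mu\bigr).
\]
If $\|X\|_*<\frac15$, then \eqref{eq:ball} holds. For a solution $u'$ of \eqref{eq:normal} define
\begin{equation}\label{eq:toda}
u''_j=u'_j+\sigma_j(\tau_ju'_{j+1}-\tau_{j-1}u'_{j-1}).
\end{equation}
With $h_j=\sigma_j(W_j-\lambda)$, equation \eqref{eq:normal} gives two other expressions for it:
\[
u''_j=(1-h_j)u'_j+2\sigma_j\tau_ju'_{j+1}=(1+h_j)u'_j-2\sigma_j\tau_{j-1}u'_{j-1}.
\]
Apply \eqref{eq:three} to the functionals $u'\mapsto u''_j$ and the Wronskian of \eqref{eq:normal}. We find that $u''$ solves a recurrence with coefficients
\begin{align*}
\wt t_j&=\tau_j/d_j,\qquad d_j=(1-h_j)(1+h_{j+1})+4\sigma_j\sigma_{j+1}\tau_j^2,\\
\wt p_j&=\frac{(1-h_{j-1})(1+h_{j+1})(W_j-\lambda)-2\sigma_{j+1}\tau_j^2(1-h_{j-1})+2\sigma_{j-1}\tau_{j-1}^2(1+h_{j+1})}{d_{j-1}d_j}.
\end{align*}
Let $\wt W_j,\wt\tau_j$ be the coefficients of its normal form.

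\begin{lemma}\label{lem:tilde}
For $|\operatorname{Im}\theta|<\rho_0$ and $\|X\|_*<\frac15$, the functions $\wt W_0$ and $\wt\tau_0$ are real, holomorphic in $(\theta,X)$, and $1$-periodic in $\theta$. They satisfy
\begin{equation}\label{eq:tilde}
\wt W_0=\cos2\pi\theta+w_0+O(\alpha\mu),\qquad\log\frac{\wt\tau_0}{\tau^0(\theta)}=\xi_0-\xi_1+O(\alpha\mu).
\end{equation}
\end{lemma}

\begin{proof}
For $|j|\le3$ we have $\sigma_j=O(r)$, $W_j-c_j=O(r)$ and $\tau_j=O(\mu)$. Hence
\[
h_j=\xi_j-\zeta_j+O(r^2),\qquad d_j=1-h_j+h_{j+1}+O(r^2),\qquad\wt p_j=W_j-\lambda+O(r^2).
\]
By Lemma~\ref{lem:weier}, $\wt W_0=W_0+O(\mu)$ and $\log(\wt\tau_0/\tau_0)=h_0-h_1+O(\mu)$. Now use \eqref{eq:Wtau} and $z_0=\zeta_0-\zeta_1$.
\end{proof}

The construction has two symmetries. Translating $s$ by $j\alpha$ gives
\begin{equation}\label{eq:shift}
\wt W_j(\theta,X)=\wt W_0\bigl(\theta_j,(X_{i+j})_i\bigr),\qquad\wt\tau_j(\theta,X)=\wt\tau_0\bigl(\theta_j,(X_{i+j})_i\bigr).
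\end{equation}
In particular, all these coefficients are defined when every shift of $X$ has norm less than $\frac15$.

Next, let $X^*_j=(w_{-j},-\xi_{-j},y_{-j})$. Replacing $(\theta,X)$ by $(-\theta,X^*)$ replaces $z_j$ by $z_{-j-1}$, and hence $\cV(s)$ by $\cV(-s)$. It also replaces $\sigma_j$ by $-\sigma_{-j}$, so that \eqref{eq:toda} commutes with $j\mapsto-j$. The reflection reverses both the sign of the Wronskian and the order of the wells. Therefore
\begin{equation}\label{eq:reflect}
\wt W_0(-\theta,X^*)=\wt W_0(\theta,X),\qquad\wt\tau_{-1}(-\theta,X^*)=\wt\tau_0(\theta,X).
\end{equation}

We now tie the parameters to the phase, with opposite signs on the even and odd wells. Let $\rho_0/2\le\rho\le\rho_0$. Given $w\in\IC_\rho$ and $\xi\in\cX_\rho$ of norm less than $r/10$, and a real number $y$ with $|y|<\mu/10$, set
\begin{equation}\label{eq:Xtheta}
X(\theta)_j=(-1)^j\bigl(w(\theta_j),\xi(\theta_j),y\bigr).
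\end{equation}
With $\theta'=\theta+\alpha/2$, define
\[
\cE_1(\theta)=\tfrac12\bigl[\wt W_0(\theta,X(\theta))-\wt W_0(\theta,-X(\theta))\bigr],\qquad
\cE_2(\theta)=\tfrac12\log\frac{\wt\tau_0(\theta',X(\theta'))}{\wt\tau_0(\theta',-X(\theta'))}.
\]
The shift of $X(\theta)$ by $j$ is $(-1)^jX(\theta_j)$. By \eqref{eq:shift}, the \emph{matching equation} $\cE_1=\cE_2=0$ therefore says that $\wt W_j$ and $\wt\tau_j$ depend on $\theta_j$ alone, and not on the parity of $j$.

\begin{prop}\label{prop:G}
For large $\alpha$, the equation $\cE_1=0$ has a unique solution $w=w(\xi,y)$ with $\|w\|_\rho\le r/20$. It is real and even when $\xi$ is real and odd. The map $\cG(\xi)=\cE_2(w(\xi,y),\xi,y)$ is holomorphic from the ball $\|\xi\|_\rho<r/10$ to $\cX_\rho$, and has the following properties.
\begin{enumerate}
\item[(G1)] $\cG$ is real, it is compatible with restriction to smaller strips, and $\cG(-J\xi)=-J\cG(\xi)$.
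\item[(G2)] $\cG'(\xi)$ is a difference operator with exponents in $\IZ+\frac12$, and $|\cG'(\xi)-D_+|_\rho\le C/\alpha$.
\item[(G3)] $|\cG'(\xi)-\cG'(\bar\xi)|_\rho\le C\alpha\|\xi-\bar\xi\|_\rho$ for any two points $\xi,\bar\xi$ of the ball.
\item[(G4)] $\|\cG(0)\|_{\rho_0}\to0$ as $y\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:tilde},
\[
\cE_1=w+e_1,\qquad\cE_2=D_+\xi+e_2,\qquad\|e_i\|_\rho=O(\alpha\mu).
\]
Apply Cauchy's estimates to the error terms of \eqref{eq:tilde} on the ball $\|X\|_*\le\frac1{10}$. Their derivatives with respect to $(w_j,\xi_j)$ are $O(4^{-|j|}\alpha\mu/r)=O(4^{-|j|}/\alpha)$. As functions of bounded sequences $(w_i,\xi_i)$, these derivatives have Lipschitz constant $O(4^{-|j|}\alpha\mu/r^2)=O(4^{-|j|}\alpha)$. The tails of a bounded sequence tend to zero in $\|\cdot\|_*$, so the total derivative is the sum of the partial ones.

It follows that $\partial_we_i$ and $\partial_\xi e_i$ are difference operators of norm $O(1/\alpha)$ and Lipschitz constant $O(\alpha)$. Their exponents are in $\IZ$ for $i=1$ and in $\IZ+\frac12$ for $i=2$. Since $\alpha\mu=r/\alpha$, the contraction principle solves $w=-e_1$, and
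\[
\cG'=D_++\partial_\xi e_2-\partial_we_2\,(1+\partial_we_1)^{-1}\partial_\xi e_1.
\]
A Neumann series gives (G2) and (G3). The $e_i$ vanish at $(w,\xi,y)=0$ and are Lipschitz in $y$, which gives (G4).

Finally, let $Y(\theta)$ be the sequence \eqref{eq:Xtheta} built from $(Jw,-J\xi,y)$. Then $Y(-\theta)=X(\theta)^*$. By \eqref{eq:reflect} and \eqref{eq:shift},
\[
\wt W_0(-\theta,\pm Y(-\theta))=\wt W_0(\theta,\pm X(\theta)),\qquad
\wt\tau_0(\alpha-\theta,\mp Y(\alpha-\theta))=\wt\tau_0(\theta,\pm X(\theta)).
\]
So this substitution changes $(\cE_1,\cE_2)$ into $(J\cE_1,-J\cE_2)$. Uniqueness of $w$ now yields (G1) and the claim about $w$.
\end{proof}

\section{Solving the matching equation by induction on scales}\label{sec:solve}

The operator $D_+$ multiplies $e(n\theta)$ by $2\cos\pi n\alpha$, so it has no bounded inverse. It has a good approximate inverse at every odd denominator $q$, because $1+T^{-1}$ divides $1+T^{-q}$, and $T^{-q}$ is close to the identity on low frequencies. The same will be true of $\cG'(\xi)$ once we know that the product of $q$ consecutive values of the function $A$ in \eqref{eq:factor} is close to the identity. We deduce this from reversibility. Put $A_0=1$ and
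\[
A_n(\theta)=A(\theta)A(\theta-\alpha)\cdots A(\theta-(n-1)\alpha).
\]

\begin{lemma}\label{lem:period}
Let $A$ be as in Lemma~\ref{lem:division}, with $\rho_0/2\le\rho\le\rho_0$. Let $q$ be an odd denominator of $\alpha$ with $\|q\alpha\|\le e^{-2\pi q}$, and put $\Gamma=\max_{0\le n\le q}\|A_n\|_\rho$. Then for $1/q\le\delta<\rho$,
\[
\|A_q-1\|_{\rho-\delta}\le Cq\,\Gamma^2e^{-\pi\delta q}.
\]
\end{lemma}

\begin{proof}
Let $\theta_*=(q-1)\alpha/2$. In the product $A_q(\theta_*)$ the middle factor is $A(0)=1$, and the others cancel in pairs $A(j\alpha)$, $A(-j\alpha)$. So $A_q(\theta_*)=1$. Reversibility also gives $A_n(\theta)^{-1}=A_n((n-1)\alpha-\theta)$, so the inverses are bounded by $\Gamma$ as well. From
\[
A_j(\theta)A_q(\theta-j\alpha)=A_q(\theta)A_j(\theta-q\alpha)
\]
we obtain $A_q(\theta_*-j\alpha)=A_j(\theta_*)^{-1}A_j(\theta_*-q\alpha)$ for $0\le j<q$. The points $j\alpha$ lie within $\|q\alpha\|$ of the $q$ distinct points of $q^{-1}\IZ/\IZ$. By Cauchy's estimate, the function $F=A_q-1$ therefore satisfies
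\[
\|F(\theta_*+j/q)\|\le\varepsilon:=C\Gamma^2\|q\alpha\|\qquad\text{for all }j.
\]
Taking the discrete Fourier transform, $\|\sum_l\hat F(n+lq)e(lq\theta_*)\|\le\varepsilon$ for every $n$. Since $\|\hat F(n)\|\le2\Gamma e^{-2\pi\rho|n|}$, we conclude that
\[
\|\hat F(n)\|\le\varepsilon+C\Gamma e^{-2\pi\rho(q-|n|)}\qquad(|n|<q/2).
\]
In the strip of width $\rho-\delta$ these modes contribute at most $q\varepsilon e^{\pi\rho q}+Cq\Gamma e^{-\pi\delta q}$. The modes $|n|>q/2$ contribute at most $C\delta^{-1}\Gamma e^{-\pi\delta q}$. The bound on $\|q\alpha\|$ completes the proof.
\end{proof}

\begin{prop}\label{prop:solve}
Let $\alpha$ be large and satisfy \eqref{eq:arith}. For all sufficiently small real $y$ there is a real odd $\xi\in\cX_{\rho_0/2}$ with $\|\xi\|_{\rho_0/2}<r/10$ and $\cG(\xi)=0$.
\end{prop}

\begin{proof}
Choose $k_0$ large, depending on $\alpha$. For $k\ge k_0$ put
\[
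\delta_k=\tfrac1{12}\,2^{k_0-k}\rho_0,\qquad\nu_k=\delta_kq_k,\qquad\rho^{(k_0)}=\rho_0,\qquad\rho^{(k+1)}=\rho^{(k)}-3\delta_k.
\]
Then $\rho^{(k)}>\rho_0/2$, and $\nu_k\ge\sqrt{q_k}$ by \eqref{eq:arith}. Hence constants depending on $\alpha$, and fixed powers of $q_k$, are much smaller than $e^{\nu_k/100}$.

We construct real odd functions $\xi^{(k)}$ on the strips of width $\rho^{(k)}$. By (G1) the operator $\cA=\cG'(\xi^{(k)})$ commutes with $J$, and by (G2) it has a factorization \eqref{eq:factor}. The inductive hypothesis is that, for the corresponding $A$,
\begin{equation}\label{eq:ind}
\|\cG(\xi^{(k)})\|_{\rho^{(k)}}\le e^{-\nu_k},\qquad\Gamma:=\max_{0\le n\le q_k}\|A_n\|_{\rho^{(k)}}\le e^{\nu_k/100}.
\end{equation}
Start with $\xi^{(k_0)}=0$. The first bound holds for small $y$ by (G4). The second holds because $\|A-1\|\le C/\alpha\le\delta_{k_0}/100$.

Assume \eqref{eq:ind}, and abbreviate $q=q_k$, $Q=q_{k+1}$, $\nu=\nu_k$, $\rho=\rho^{(k)}-\delta_k$. Lemma~\ref{lem:period} gives
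\begin{equation}\label{eq:Aq}
\|A_q-1\|_\rho\le e^{-2\nu}.
\end{equation}

\emph{Step 1: an approximate inverse.} Fix a smooth even function $0\le\Theta\le1$ which equals $1$ on $[-\frac18,\frac18]$ and vanishes outside $[-\frac14,\frac14]$. Let $\Pi$ and $R_0$ be the Fourier multipliers
\[
\Theta(n/Q)\qquad\text{and}\qquad\frac{\Theta(n/Q)}{1+e(-nq\alpha)}.
\]
Since $\|q\alpha\|<1/Q$, the denominator has modulus at least $\sqrt2$ on the support of the numerator. Both symbols are thus of the form $F(n/Q)$ with $F$ compactly supported and bounded in $C^2$, uniformly in $k$. So $\Pi$ and $R_0$ have bounded norm on $\cX_\rho$, and $(1+T^{-q})R_0=\Pi$.

Put $S=AT^{-1}$, so that $S^n=A_nT^{-n}$, and define
\[
R=T^{-1/2}\sum_{n=0}^{q-1}(-S)^nR_0\,\cU^{-1}.
\]
Because $q$ is odd, $(1+S)\sum_{n<q}(-S)^n=1+S^q$. Therefore
\[
\cA R=1-\mathsf H+\mathsf E,\qquad\mathsf H=\cU(1-\Pi)\cU^{-1},\qquad\mathsf E=\cU(A_q-1)T^{-q}R_0\,\cU^{-1}.
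\]
On $\cX_\rho$ we have $\|R\|\le Cq\Gamma\le e^{\nu/40}$, and $\|\mathsf E\|\le Ce^{-2\nu}$ by \eqref{eq:Aq}. The multiplier $1-\Pi$ vanishes for $|n|\le Q/8$, and $\rho-\rho^{(k+1)}=4\delta_{k+1}$. Hence
\begin{equation}\label{eq:H}
\|\mathsf Hh\|_{\rho^{(k+1)}}\le C\delta_{k+1}^{-1}e^{-\pi\nu_{k+1}}\|h\|_\rho.
\end{equation}
Now replace each of $R,\mathsf H,\mathsf E$ by its average with its conjugate under $J$. As $\cA$ commutes with $J$, the identity $\cA R=1-\mathsf H+\mathsf E$ and all the bounds persist. The three operators then preserve real odd functions.

\emph{Step 2: the correction.} On the real odd functions with $\|h\|_\rho\le2e^{-\nu}$, consider
\[
\Phi(h)=(1-\mathsf H)h-\cG(\xi^{(k)}+Rh).
\]
We have $\|\Phi(0)\|_\rho\le e^{-\nu}$ and
\[
\Phi'(h)=-\mathsf E-\bigl(\cG'(\xi^{(k)}+Rh)-\cA\bigr)R.
\]
By (G3), $\|\Phi'(h)\|\le Ce^{-2\nu}+C\alpha\|R\|^2e^{-\nu}\le\frac12$. So $\Phi$ has a fixed point $h$. Set $\xi^{(k+1)}=\xi^{(k)}+Rh$. Then $\cG(\xi^{(k+1)})=-\mathsf Hh$, and \eqref{eq:H} gives the first bound of \eqref{eq:ind} for $k+1$. Moreover,
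\begin{equation}\label{eq:increment}
\|\xi^{(k+1)}-\xi^{(k)}\|_\rho\le e^{-0.95\nu}.
\end{equation}
For large $k_0$ the sum of these bounds is less than $r/20$. So all the functions used lie in the domain of $\cG$.

\emph{Step 3: the new products.} Let $A'$ be the function in \eqref{eq:factor} for $\cG'(\xi^{(k+1)})$. By (G3), \eqref{eq:increment} and Lemma~\ref{lem:division}, $\|A'-A\|_\rho\le\varepsilon:=e^{-0.9\nu}$. Expanding the products, for $n\le q$,
\[
\|A'_n-A_n\|_\rho\le\Gamma\bigl((1+\Gamma\varepsilon)^q-1\bigr)\le e^{-0.8\nu}.
\]
With \eqref{eq:Aq} this gives $\|A'_q\|_\rho\le1+2e^{-0.8\nu}$. Cutting into blocks of length $q$, we get for all $n\le Q$
\[
\|A'_n\|_\rho\le2\Gamma\exp\bigl(2e^{-0.8\nu}Q/q\bigr)\le e^{\delta_{k+1}Q/100}.
\]
This is the second bound of \eqref{eq:ind} for $k+1$.

By \eqref{eq:increment} the $\xi^{(k)}$ converge in $\cX_{\rho_0/2}$. By \eqref{eq:ind} the limit solves $\cG(\xi)=0$.
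\end{proof}

\section{Proofs of Theorems~\ref{th:main} and~\ref{th:hidden}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:hidden}]
Fix a small $y\ne0$. Take $\xi$ from Proposition~\ref{prop:solve} and $w=w(\xi,y)$. Let $\zeta(\theta)$ be the value of $\xi(\theta)\in\cX$ at $\lambda=\cos2\pi\theta$, and put $z=D_+\zeta$. Then $w$ is real and even, and $z$ is real and odd.

For the sequence \eqref{eq:Xtheta}, formula \eqref{eq:xi} gives $z_j=(-1)^jz(\theta_j-\frac\alpha2)$. Since $w$ and $z$ are $1$-periodic, the values of \eqref{eq:pot} on the orbit $s=\theta+n$ are those of the single function
\begin{align*}
\cV_*(s)&=2\cosh\gamma+\sum_j\bigl[v(s_j)+\mu\cos(2\pi s_j)g_1(s_j)\bigr]+\cV_1(s),\\
\cV_1(s)&=\sum_j(-1)^j\bigl[\mu(wg_1)(s_j)+\mu yg_3(s_j)+(zg_2)(s_j-\tfrac\alpha2)\bigr].
\end{align*}
It is real-analytic, even and $2\alpha$-periodic. Define $V(x)=\cV_*(2\alpha x)$. Then $H(\omega\theta,\omega)\psi=\mu\lambda\psi$ is equation \eqref{eq:chain}.

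\emph{The reduced equation.} Put $W(\theta)=\wt W_0(\theta,X(\theta))$ and $\tau(\theta,\cdot)=\wt\tau_0(\theta,X(\theta))$. Statement (1) follows from \eqref{eq:tilde}. Since $\cE_1=\cE_2=0$, we have $\wt W_j=W(\theta_j)$ and $\wt\tau_j=\tau(\theta_j,\cdot)$ for every $j$. Thus the normal form of the recurrence for $u''$ is \eqref{eq:reduced}.

The matrix which sends $(\psi(n_j),\psi(n_j+1))$ to $(\ell_j(\psi),\ell_{j+1}(\psi))$ is bounded by a constant depending only on $\alpha$. Its determinant is $1/t_j$, which is bounded below by \eqref{eq:t0}. The two normalizations and the change \eqref{eq:toda} also act on consecutive pairs by bounded matrices with bounded inverses. This proves (2).

\emph{The spectrum.} Take $\theta=\frac14$, so that $\cos2\pi\theta=0$. Then $\cV_*(\theta+n)-U(\theta+n)=O(\mu r)$ for $|n|\le\alpha/4$. Let $\psi$ be the restriction of $\varphi(\theta+n)$ to this range. It satisfies $\|H\psi\|\le C\mu r\|\psi\|$, which proves (3).

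\emph{The minimal period.} We have $\cV_*(0)<2\cosh\gamma-c$, whereas $\cV_*(s)=2\cosh\gamma+O(r)$ when $\operatorname{dist}(s,\alpha\IZ)\ge\alpha/3$. Any number outside $\alpha\IZ$ has a multiple at distance at least $\alpha/3$ from $\alpha\IZ$. So every period of $\cV_*$ lies in $\alpha\IZ$.

Suppose that $\alpha$ is a period. Since $\cV_*(s)-\cV_*(s+\alpha)=2\cV_1(s)$, this means $\cV_1\equiv0$. Put
\[
\Lambda=\mu|y|+\mu\sup_\IR|w|+\sup_\IR|z|,\qquad\varepsilon=e^{-\alpha^2/10}.
\]
Evaluating $\cV_1$ for $|s-\frac\alpha2|\le\frac12$ gives $\sup|z|\le C\varepsilon\Lambda$. Evaluating it for $|s|\le1$ and dividing by $g(s)$ gives
\[
\mu\,\bigl|w(s)N(s)/G_1(s)+ys^2\bigr|\le C\varepsilon\Lambda.
\]
The first term is $1$-periodic. Comparing $s=0$ with $s=1$, we get $\mu|y|\le C\varepsilon\Lambda$, and then $\mu\sup|w|\le C\varepsilon\Lambda$. So $\Lambda\le C\varepsilon\Lambda$, which is impossible for large $\alpha$ since $y\ne0$. Hence $V$ has minimal period one.
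\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{The frequency.} Let $\alpha=[a_0;a_1,a_2,\dots]$ have convergents $p_k/q_k$. Take $a_0$ large, $a_1=1$, and $a_{k+1}=2\lceil e^{2\beta p_k}\rceil$ for $k\ge1$. Then all $q_k$ are odd, and $q_k^{-1}\log q_{k+1}\to2\beta\alpha$. Thus \eqref{eq:arith} holds and $\beta(\alpha)=2\beta\alpha$.

Put $\omega=1/(2\alpha)$. Since $|n\omega-l|=|n-2l\alpha|/(2\alpha)$,
\[
\beta(\omega)=\limsup_{l\to\infty}\frac{-\log\|2l\alpha\|}{2l\alpha}.
\]
The choice $l=q_k$ gives $\beta(\omega)\ge\beta$. Conversely, suppose $\|2l\alpha\|<1/(4l)$. By Legendre's theorem, $2l=iq_k$ and $\|2l\alpha\|=i\|q_k\alpha\|$ for some $i$ and $k$, where $k\to\infty$ with $l$. As $q_k$ is odd, $i\ge2$. So the quotient above is at most $-\log\|q_k\alpha\|/(2q_k\alpha)=\beta+o(1)$. Hence $\beta(\omega)=\beta$.

Let $V,W,\tau$ be given by Theorem~\ref{th:hidden}, and put $I=(-\mu/2,\mu/2)$. Statement (1) follows from part (3) of that theorem.

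\emph{The Lyapunov exponent.} Fix $E=\mu\lambda\in I$ and drop $\lambda$ from $\tau$. With $\Psi_j=(f_j,\tau(\theta_{j-1})f_{j-1})^{\mathsf T}$, equation \eqref{eq:reduced} becomes
\[
\Psi_{j+1}=B(\theta_j)\Psi_j,\qquad B=\begin{bmatrix}(W-\lambda)/\tau&-1/\tau\\ \tau&0\end{bmatrix},\qquad\det B=1.
\]
We have $\|B\|\le C\mu e^{\gamma\alpha}\le e^{\gamma\alpha}$ for $|\operatorname{Im}\theta|<\rho_0/2$. Let $\cL(\rho)$ be the Lyapunov exponent of $B(\cdot+i\rho)$. Since $n_j/j\to\alpha$, part (2) of Theorem~\ref{th:hidden} gives $\cL(0)=\alpha L(E)$. In particular $L(E)\le\gamma$.

For the lower bound we argue as in \cite{SorSpe}. Let $\rho=\rho_0/8$. On the line $\operatorname{Im}\theta=\rho$ the function $\cos2\pi\theta$ stays away from $[-1,1]$, so $|W-\lambda|\ge c$ there. By induction, the solution of \eqref{eq:reduced} with $f_{-1}=0$, $f_0=1$ satisfies $|f_{j+1}|\ge c\mu e^{\gamma\alpha}|f_j|$ for $j\ge0$. Hence $\cL(\rho)\ge\gamma\alpha+\log\mu-C$, while $\cL(2\rho)\le\gamma\alpha+\log\mu+C$. By subharmonicity $\cL$ is convex, and so
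\[
\alpha L(E)=\cL(0)\ge2\cL(\rho)-\cL(2\rho)\ge\gamma\alpha-4\log\alpha-C.
\]
For large $a_0$ this proves (2), and also shows that $L>0$ on $I$.

\emph{The spectral type.} Let $x=\omega\theta$ be arbitrary, and suppose that $H(x,\omega)\psi=E\psi$ with $\psi\in\ell^2(\IZ)$ and $E\in I$. By Theorem~\ref{th:hidden}, the corresponding vectors $\Psi_j$ tend to zero as $|j|\to\infty$. Since $\beta(\alpha)=2\beta\alpha>\gamma\alpha$, Lemma~\ref{lem:gordon} applies with $a=\gamma\alpha$ and gives $\psi=0$. So there are no eigenvalues in $I$.

By the Ishii--Pastur theorem, for almost every $x$ there is no absolutely continuous spectrum in an open interval on which $L>0$. By Last and Simon \cite{LasSim}, the absolutely continuous spectrum of $H(x,\omega)$ does not depend on $x$. This proves (3).
\end{proof}

\end{document}
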